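# Castelnuovo's lemma and Reid's conjectures on surfaces with K² < 4χ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Eisenbud–Harris conjecture on points in symmetric position that impose few conditions on quadrics. We deduce three conjectures of Reid on surfaces of general type. They concern the quadrics through a canonical surface, pencils of small genus, and the algebraic fundamental group when $K^2<4\chi$.

## 1. Introduction

For a projective scheme $Z$, let $h_Z(2)$ be the number of conditions that $Z$ imposes on quadrics. The *quadric hull* of $Z$ is the intersection of the quadrics containing it.

Let $k$ be a field of characteristic zero. A set $\Gamma=\{p_1,\dots,p_d\}$ spanning $\mathbb P^r_k$ is in *symmetric position* if the symmetric group acts on $k$ by field automorphisms with $\sigma(p_i)=p_{\sigma(i)}$. The generic hyperplane section of an irreducible nondegenerate complex curve has this property over its splitting field [ACGH, III.1].

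**Theorem A.** *Let $\Gamma\subset\mathbb P^r$ consist of $d$ points in symmetric position. Suppose that*
$$h_\Gamma(2)=2r+1+\alpha,\qquad 0\le\alpha\le r-3,\qquad d\ge 2r+2\alpha+3 .$$
*Then $\Gamma$ lies on a geometrically irreducible curve of degree at most $r+\alpha$, which is a component of its quadric hull.*

This is the Eisenbud–Harris conjecture for points [EH, EGH], as stated in [Pe, §2.2]. It was known for $\alpha=0$ (Castelnuovo), $\alpha=1$ (Fano, Eisenbud–Harris) and $\alpha=2,3$ (Petrakiev [Pe]). For general $\alpha$, the results of [EH] require $d$ to be exponential in $r$. A recent refinement of the case $\alpha=1$ is in [LY]. The bound $\alpha\le r-3$ is sharp [Pe].

In the next three theorems, $X$ is a smooth minimal complex surface of general type with invariants $K^2,p_g,q,\chi$.

**Theorem B.** *Suppose that the canonical map of $X$ is birational and $K^2<4p_g+q-12$. Then the canonical image lies on a three-dimensional component of its quadric hull, of degree at most $K^2-2p_g-q+4$.*

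Reid conjectured that the canonical image is not cut out by quadrics when $K^2<4p_g-12$ ([R1, p. 541], [R2]). This was known near the Castelnuovo line $K^2=3p_g-7$ [AK, Ko], and for regular even surfaces; see [En, Conjecture 5.33].

**Theorem C.** *For each $g\ge2$ there is a constant $b_g$ such that, if*
$$K^2\le \frac{4g}{g+1}\,\chi-b_g,$$
*then $X$ has a fibration whose general fibre has genus at most $g$. The coefficient $4g/(g+1)$ is optimal.*

This proves the conjecture in [R2, (0.0)], which asks for such a statement with coefficients tending to $4$.

**Theorem D.** *If $K^2<4\chi$, then either $\pi_1^{\rm alg}(X)$ is finite, or it has an open subgroup isomorphic to $\pi_1^{\rm alg}$ of a smooth projective curve of positive genus.*

This is [R1, Conjecture 4]. It was known for $K^2<3\chi$ by work of Horikawa and Reid, and for surfaces with an irregular étale cover by Pardini [Pa] and Xiao [X]; see [MP1, MP2]. A minimal surface of general type with $p_g=0$ and $K^2=3$ has no irregular étale cover [MP1, Theorem 1.2]. Theorem D therefore shows that its algebraic fundamental group is finite, which answers a question in [MP1].

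We make no claim about the topological fundamental group, about Theorem A under the weaker hypothesis of uniform position, or about the companion conjecture of [EH] on the genus of curves.

**Method.** The starting point is the idea behind Sun's Clifford theorem for surfaces [S]. One applies the Clifford–Hopf multiplication inequality to *restricted* linear systems, and uses the Hodge index theorem to turn the resulting bounds into pencils. Here one restricted system consists of residues. The other is chosen by an extremal principle, as in the work of Hamidoune [H] and Petridis [Pt] on sumsets.

The use of the pencil of hyperplanes through $r-1$ points of $\Gamma$ goes back to Fano and Eisenbud–Harris, and our use of symmetry follows Petrakiev. The route from points to surfaces is the one proposed by Reid.

## 2. Preliminaries

Products of subspaces of a ring denote linear spans of products. We use two standard facts [ACGH, III.2].

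* **(F1)** If $Z\subset\mathbb P^N$ is reduced, nondegenerate and of pure positive dimension, a general hyperplane section $Z'$ satisfies $h_{Z'}(2)\le h_Z(2)-(N+1)$.
* **(F2)** Any $\delta$ points in linearly general position in $\mathbb P^N$ impose at least $\min(\delta,2N+1)$ conditions on quadrics.

Let $T$ be a finite set. Call a subspace $E\subset k^T$ *uniform* if its restriction $E|_{T'}$ has dimension $\min(\dim E,|T'|)$ for every $T'\subset T$.

Suppose that $\mathrm{Sym}(T)$ acts on $k$, and on $k^T$ by $(\sigma y)_{\sigma p}=\sigma(y_p)$. Then **every stable subspace is uniform**, because $\dim E|_{T'}$ depends only on $|T'|$.

We need the Clifford–Hopf inequality in the following form.

**Lemma 1.** *If $E,E'\subset k^T$ are uniform and $\dim E+\dim E'>|T|$, then $EE'=k^T$.*

*Proof.* Given $p\in T$, write $T\setminus\{p\}=T_1\sqcup T_2$ with $|T_1|<\dim E$ and $|T_2|<\dim E'$. Choose elements of $E$ and $E'$ that vanish on $T_1$ and $T_2$ respectively, but not at $p$. Their product is supported exactly at $p$. ∎

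## 3. The quadric hull is a curve along Γ

This section proves the main step.

**Proposition 2.** *Under the hypotheses of Theorem A, the quadric hull is a smooth curve near each point of $\Gamma$.*

We cut out a curve germ with some of the quadrics through $\Gamma$. We then use a residue identity to show that all the other quadrics vanish on it.

### 3.1. Coordinates and curve germs

Put $n=r-1$, so that $n\ge\alpha+2$. By symmetry and nondegeneracy, no point of $\Gamma$ lies on a coordinate hyperplane. We work in a standard affine chart.

Let $V$ be the space of polynomials of degree at most one, so $\dim V=n+2$. Let $\mathcal Q\subset \mathrm{Sym}^2V$ be the space of quadrics through $\Gamma$. The image of $V$ in $k^\Gamma$ is uniform, so $\Gamma$ is in linearly general position.

Choose a subset $S\sqcup\{p_s,p_t\}\subset\Gamma$ with $|S|=n$. Let $x_p$ $(p\in S)$, $s$, $t$ be the dual basis of $V$, and put $P=\langle s,t\rangle$. In this basis, elements of $\mathcal Q$ contain no squares. For a space $E$ of functions, $E(-S)$ denotes the subspace vanishing on $S$.

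Compute for the moment in $k^\Gamma$. We have $\dim V^2(-S)=n+3+\alpha$. Define
$$c_V=\dim V^2(-S)/PV,\qquad \gamma=\alpha-c_V .$$
Thus $\dim PV=n+3+\gamma$.

Multiplication by $s$ is injective on $V$, since $s$ has exactly $n+1$ zeros on $\Gamma$ and $d\ge 2n+3$. The space $PV$ is spanned by $sV$, $t^2$ and the $tx_p$, and among these only $t^2$ is nonzero at $p_t$. Hence the $tx_p$ span a space of dimension $\gamma$ modulo $sV$. In particular,
$$0\le\gamma,\ c_V\le\alpha\le n-2 .$$

By symmetry, any $\gamma$ of the $tx_p$ form a basis of this span. The same holds with $t$ and any $x_i$ interchanged. We obtain:

**(★)** *Let $i\in S$ and $A\subset S\setminus\{i\}$, with $|A|\ge\min(\gamma-1,c_V)$. For each $p\in S\setminus\{i\}$ we have, on $\Gamma$,*
$$x_ix_p\in\sum_{l\in A}k\,x_ix_l+PV .$$

Indeed, if $|A|\ge\gamma-1$, then $x_it$ and the $x_ix_l$ $(l\in A)$ already span all the $x_ix_p$ modulo $sV$. For the other bound, the $x_ix_p$ span a space of some dimension $\rho\le c_V$ modulo $PV$, and by symmetry any $\rho$ of them form a basis.

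Since $\gamma\le n-2$, for distinct $p,i\in S$ there are elements of $\mathcal Q$ of the form
$$Q_{p,t}\in tx_p+\sum_{l\ne p}k\,tx_l+sV,\qquad
Q_{p,i}\in x_ix_p+\sum_{l\ne i,p}k\,x_ix_l+PV .$$
Choose them equivariantly for $G=\mathrm{Sym}(S)$, by averaging one of each type over its stabilizer and then translating.

Their differentials at $p$ lie in $dt+k\,ds$ and $dx_i+k\,ds+k\,dt$ respectively. So, for fixed $p$, these $n$ quadrics define a smooth curve germ $C_p\subset\mathbb P^{n+1}$ with local parameter $\tau=s|_{C_p}$.

It suffices to prove that every $Q\in\mathcal Q$ vanishes on $C_p$. **Suppose not**, and let $m\ge1$ be the least order of vanishing of an element of $\mathcal Q$ on $C_p$. By equivariance, $m$ does not depend on $p\in S$.

### 3.2. Duality and residues

Consider the rings
$$\mathcal A=k^{\Gamma\setminus S}\times\prod_{p\in S}k((\tau)),\qquad
\mathcal O=k^{\Gamma\setminus S}\times\prod_{p\in S}k[[\tau]] .$$
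Let $\mathcal I=0\times\prod_p\tau^mk[[\tau]]$ and $R=\mathcal O/\mathcal I$. Polynomials map to $\mathcal O$ by evaluation on $\Gamma\setminus S$ and restriction to the $C_p$. This map is $G$-equivariant and sends $\mathcal Q$ into $\mathcal I$. Thus $V^2\subset R$ maps isomorphically onto $V^2\subset k^\Gamma$.

We write $\hat E\subset\mathcal O$ for the preimage of a subspace $E\subset R$, and $\hat z$ for a lift of $z\in R$. For $y\in\mathcal A$ and $D\in\mathcal I$, define
$$\operatorname{tr}(y)=\sum_{p\notin S}y_p+\sum_{p\in S}[\tau^{m-1}]\,y_p,\qquad
\operatorname{res}_p(y)=[\tau^{-1}]\,y_p,\qquad o_p(D)=[\tau^m]\,D_p ,$$
where $[\tau^j]$ extracts a coefficient. If $\varphi\in\mathcal A$ has at most simple poles, $y\in\mathcal O$ and $D\in\mathcal I$, then
$$\operatorname{tr}(\varphi yD)=\sum_{p\in S}\operatorname{res}_p(\varphi)\,y(p)\,o_p(D).\tag{1}$$
We shall find $p$ such that $o_p(Q)=0$ for all $Q\in\mathcal Q$. This contradicts the definition of $m$.

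The pairing $\operatorname{tr}(yz)$ is nondegenerate on $R$. Put
$$W=(V^2)^\perp,\qquad V^+=V^2=W^\perp,\qquad W^+=V^\perp .$$
For $E\in\{V,W\}$ we have $VE\subset E^+$ and $\dim E^+=\dim E+n+1+\alpha$.

Let $f_E=\dim E|_S$. Then $f_V=n$, and we claim that $f_W\ge\alpha+2$.

* If $m=1$, then $W$ is a uniform subspace of $k^\Gamma$ of dimension $d-h_\Gamma(2)\ge\alpha+2$. The claim follows.
* If $m\ge2$, suppose that $\sum_p\eta_pz(p)=0$ for all $z\in W$. Then the element $(\eta_p\tau^{m-1})_{p\in S}$ lies in $W^\perp=V^2$. It vanishes on $\Gamma$, so it is zero. Thus $f_W=n$.

As $E|_S$ is uniform and nonzero, multiplication by the $x_p$ gives $E^+|_S=k^S$. Therefore $\dim E^+(-S)=\dim E+\alpha+1$. Define
$$c_E=\dim E^+(-S)/PE,\qquad L_E=\{\varphi\in\mathcal A:\varphi P\subset\hat E\}.$$
This agrees with the earlier definition of $c_V$. Elements of $L_E$ have at most simple poles, and $\operatorname{res}L_E\subset k^S$ is uniform.

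**Lemma 3.** *We have $\dim\operatorname{res}L_V\ge n-\gamma$ and $\dim\operatorname{res}L_W\ge c_W+1$.*

*Proof.* Let $N_E=\{(u,v)\in E\oplus E:tu=sv\text{ in }R\}$. Its dimension is
$$2\dim E-\dim PE=\dim E-\alpha-1+c_E .$$

The projection $(u,v)\mapsto u$ is injective. We have seen this for $V$. If $v\in W$ and $sv=0$, then $\operatorname{tr}(v\,\cdot)$ is a combination of evaluations at $S\cup\{p_t\}$. It kills $V^2$, so $v=0$.

Now consider the map $(u,v)\mapsto u|_S$. For $E=W$, its kernel has dimension at most $\dim W-f_W$, so its rank is at least $c_W+1$. For $E=V$, an element of the kernel has $u\in P$ and $u(p_t)=0$, so $u\in ks$. The rank is then $n-\gamma$.

It remains to realize $u|_S$ as a residue vector. Take $(u,v)\in N_V$ and $(u',v')\in N_W$, and put
$$D=t\hat u-s\hat v,\qquad D'=t\hat u'-s\hat v',\qquad y=\hat u\hat v'-\hat u'\hat v .$$
Then $D,D'\in\mathcal I$, and their coefficients $o_p$ do not depend on the lifts. The element $y$ vanishes on $\Gamma\setminus S$, where $(s,t)\neq(0,0)$. It also satisfies $sy=\hat u'D-\hat uD'$. Since $W\perp V^2$,
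$$0=\operatorname{tr}(x_py)=u'(p)\,o_p(D)-u(p)\,o_p(D').$$

First take the pair $(u,v)$ given by $Q_{p,t}$. It has $u(p)=1$ and $o_p(D)=0$. Hence $o_p(D')=0$ for every $(u',v')$. Next choose $(u',v')$ with $u'(p)\ne0$, which is possible by uniformity. Hence $o_p(D)=0$ for every $(u,v)$.

For $(u,v)$ in either $N_E$, now define $\varphi_p=\hat u_p/\tau$ for $p\in S$. On $\Gamma\setminus S$ define $\varphi$ by $\varphi\cdot(s,t)=(u,v)$. Then $\varphi s=\hat u$, and the vanishing just proved gives $\varphi t-\hat v\in\mathcal I$. So $\varphi\in L_E$ and $\operatorname{res}\varphi=u|_S$. ∎

We now choose which side of the duality supplies the residues:
$$(L,F)=\begin{cases}(L_V,W)&\text{if }c_W\le c_V,\\ (L_W,V)&\text{if }c_W>c_V.\end{cases}$$
Put $c=c_F$, $f=f_F$ and $\ell=\min(\dim\operatorname{res}L,\ n-\gamma)$. In both cases
$$\operatorname{tr}(L\cdot P\cdot V\cdot\hat F)=0,\tag{2}$$
$$f\ge\alpha+2\ge c+2,\qquad \ell+f\ge n+c+2.\tag{3}$$
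To check the last inequality, note that in the first case $\ell=n-\alpha+c_V$ and $f\ge\alpha+2$. In the second case $f=n$, and both $c_W+1$ and $n-\gamma$ are at least $c_V+2$.

### 3.3. Quadrics of the form (★)

**Lemma 4.** *Let $i\in S$, and let $Q=x_iu+su'+tu''\in\mathcal Q$ with $u,u',u''\in V$. Then $o_p(Q)=0$ for all $p\in S\setminus\{i\}$.*

*Proof.* If $\varphi\in L$ and $\operatorname{res}_i\varphi=0$, then $\varphi x_i\in\mathcal O$. So $\mu\mapsto\operatorname{tr}(\varphi x_i\mu)$ is a functional on $R$, and it kills $PF$ by (2). Let $L'$ consist of those $\varphi$ with $\operatorname{res}_i\varphi=0$ for which this functional kills all of $F^+(-S)$.

The codimension of $L'$ in $L$ is at most $c+1$. By (3), $\operatorname{res}L'$ is a uniform subspace of $k^{S\setminus\{i\}}$ of dimension at least $n+1-f$. For $\varphi\in L'$ there are scalars $\eta_p(\varphi)$ with
$$\operatorname{tr}(\varphi x_i\mu)=\sum_{p\in S}\eta_p(\varphi)\mu(p)\qquad(\mu\in F^+).$$

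The space $\{z\in F:x_iz\in PF\}$ has codimension at most $c+1<f$ in $F$, and its elements vanish at $i$. Its restriction to $S\setminus\{i\}$ is therefore nonzero and uniform. Given $p\ne i$, choose $z$ in this space with $z(p)=1$, and choose $D\in\mathcal I\cap(x_i\hat z+P\hat F)$. By (1) and (2),
$$\eta_p(\varphi)=\operatorname{tr}(\varphi x_ix_pz)=\operatorname{tr}(\varphi x_pD)=\theta_p\operatorname{res}_p(\varphi),$$
where $\theta_p=o_p(D)$ does not depend on $\varphi\in L'$.

Now let $Q$ be as in the statement, so that $u(i)=0$. For any $z\in F$ and $\varphi\in L'$, (2) gives $\operatorname{tr}(\varphi\hat zQ)=\operatorname{tr}(\varphi x_iuz)$. Expanding both sides, we get
$$\sum_{p\ne i}\bigl(o_p(Q)-\theta_pu(p)\bigr)\operatorname{res}_p(\varphi)\,z(p)=0 .$$
The uniform spaces $\operatorname{res}L'$ and $F|_{S\setminus\{i\}}$ have dimensions adding up to at least $n$. Lemma 1 gives $o_p(Q)=\theta_pu(p)$ for every such $Q$.

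Finally, take $Q=Q_{p,i}$. It vanishes on $C_p$ and has $u(p)=1$. Hence $\theta_p=0$. ∎

### 3.4. An extremal subspace

Write $S=J\sqcup T$ with $|J|=\gamma$. Then $|T|=n-\gamma\ge c_V+2$. Put $F_0=F(-J)$.

For $I\subset J$ and a subspace $Z\subset F_0$, let $M_I(Z)$ be the image of $\sum_{i\in I}x_iZ$ in the $c$-dimensional space $F^+(-S)/PF$. The function
$$\psi(Z)=\dim M_J(Z)-\dim Z$$
satisfies $\psi(Z+Z')+\psi(Z\cap Z')\le\psi(Z)+\psi(Z')$. So the subspaces minimizing $\psi$ are closed under intersection. Let $U$ be the smallest one. It is stable under $\mathrm{Sym}(T)$.

Put $e=\dim F_0/U$. The choice of $U$ gives
$$\dim M_J(U)\le c-e,\qquad \dim M_J(U)/M_J(Z)<\dim U/Z\quad\text{for }Z\subsetneq U.\tag{4}$$

We have $\dim U|_T\ge f-\gamma-e$ and $\dim(\operatorname{res}L)|_T=\ell$. If $L'\subset L$ has codimension at most $c-e+1$, then (3) gives
$$\dim(\operatorname{res}L')|_T+\dim U|_T\ge\ell+f-\gamma-c-1>|T| .$$
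By Lemma 1, if $L'$ is also stable under $\mathrm{Sym}(T)$, then
$$(\operatorname{res}L')|_T\cdot U|_T=k^T.\tag{5}$$

For distinct $i,p\in S$ and $\varphi\in L$, we have $\varphi x_ix_p\in\mathcal O$. We may therefore define
$$[\varphi,z]_{ip}=\operatorname{tr}(\varphi x_ix_pz)\qquad(z\in F).$$

**Lemma 5.** *Let $j\in J$, $\varphi\in L$ and $z\in F_0$. Let $A$ be either $J\setminus\{j\}$ or $T$. If $[\varphi,z]_{jl}=0$ for all $l\in A$, then $[\varphi,z]_{jp}=0$ for all $p\in S\setminus\{j\}$.*

*Proof.* Both choices of $A$ satisfy the hypothesis of (★). So there is $Q\in\mathcal Q$ in $x_jx_p+\sum_{l\in A}k\,x_jx_l+PV$. By (2) and the hypothesis, $[\varphi,z]_{jp}=\operatorname{tr}(\varphi\hat zQ)$. In the expansion (1), the term at $j$ vanishes because $z(j)=0$. The other terms vanish by Lemma 4. ∎

For $I\subset J$, put
$$L_I=\{\varphi\in L:\ [\varphi,z]_{ip}=0\ \text{ for all } i\in I,\ p\in S\setminus\{i\},\ z\in U\}.$$
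These spaces are stable under $\mathrm{Sym}(T)$.

**Lemma 6.** *The codimension of $L_I$ in $L$ is at most $\dim M_I(U)$.*

*Proof.* This is clear for $I=\emptyset$. Assume it for $I$, and let $I'=I\sqcup\{j\}\subset J$. We first prove a weaker bound for $L_{I'}$ and then use it to get the stated one.

*Step 1.* Let $H=\{\varphi\in L_I:\operatorname{res}_j\varphi=0\}$. For $\varphi\in H$, the formula $\lambda_\varphi(\mu)=\operatorname{tr}(\varphi x_j\mu)$ defines a functional on $M_J(U)$ that kills $M_I(U)$. If $\lambda_\varphi=0$, then $\varphi\in L_{I'}$, by Lemma 5 with $A=J\setminus\{j\}$. Therefore
$$\operatorname{codim}_L L_{I'}\le\dim M_I(U)+1+\dim M_J(U)/M_I(U)\le c-e+1 .$$
By (5), for each $p\in T$ some element of $L_{I'}$ has nonzero residue at $p$.

*Step 2.* Let
$$Z=\Bigl\{z\in U:\ x_jz\in\sum_{i\in I}x_iU+PF\Bigr\}.$$
Then $\dim U/Z=\dim M_{I'}(U)/M_I(U)$. So it suffices to prove $\dim L_I/L_{I'}\le\dim U/Z$.

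For $z\in Z$, choose $D\in\mathcal I$ lying in $x_j\hat z+\sum_{i\in I}x_i\hat U+P\hat F$. For $\varphi\in L_I$ and $p\in S\setminus I$, the definition of $L_I$ together with (1) and (2) gives
$$\operatorname{tr}(\varphi x_px_j\hat z)=\operatorname{tr}(\varphi x_pD)=\operatorname{res}_p(\varphi)\,o_p(D).\tag{6}$$

Let $p\in T$, and take $\varphi\in L_{I'}$ with $\operatorname{res}_p\varphi\neq0$. The left side of (6) is zero, so $o_p(D)=0$. Applying (6) again, we get $[\varphi,z]_{jp}=0$ for *all* $\varphi\in L_I$ and $p\in T$. Lemma 5 with $A=T$ now gives
$$[\varphi,z]_{jp}=0\qquad(\varphi\in L_I,\ z\in Z,\ p\ne j).\tag{7}$$

*Step 3.* If $Z=U$, then (7) says that $L_{I'}=L_I$, and we are done.

Otherwise let $\varphi\in H$. By (7), $\lambda_\varphi$ kills $x_pZ$ for $p\in J\setminus\{j\}$. By (6) with $p=j$, it also kills $x_jZ$. So it factors through $M_J(U)/M_J(Z)$. The strict inequality in (4) gives
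$$\dim L_I/L_{I'}\le1+\dim M_J(U)/M_J(Z)\le\dim U/Z .\qquad∎$$

### 3.5. Proof of Proposition 2

Fix $p\in T$ and $Q\in\mathcal Q$. Suppose that $Q$ contains a monomial $x_ix_l$ with $i,l\in T$. Since $i\ne l$, we may assume $i\neq p$. By (★) with $A=J$, we can remove this monomial by subtracting a multiple of a quadric of $\mathcal Q$ lying in
$$x_ix_l+\sum_{j\in J}k\,x_ix_j+PV .$$
By Lemma 4, this does not change $o_p(Q)$.

We may therefore assume that, modulo $PV$, the quadric $Q$ is a combination of monomials $x_jx_l$ with $j\in J$ and $l\ne j$. For $\varphi\in L_J$ and $z\in U$ we then have
$$0=\operatorname{tr}(\varphi\hat zQ)=\sum_{l\in T}\operatorname{res}_l(\varphi)\,z(l)\,o_l(Q).$$
By Lemma 6 and (4), $L_J$ has codimension at most $c-e$. So (5) applies and gives $o_p(Q)=0$.

Since $Q$ was arbitrary, this contradicts the definition of $m$. Hence the quadric hull equals $C_p$ near $p$. By symmetry it is a smooth curve near every point of $\Gamma$. ∎

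## 4. Proof of Theorem A

We may assume that $k$ is finitely generated, and embed it in $\mathbb C$. By Proposition 2, each $p\in\Gamma$ lies on exactly one geometric component of the hull. This component is a curve, which we again call $C_p$. The relation $C_p=C_{p'}$ is invariant under the symmetric group, so these curves are either all equal or all distinct.

Let $C$ be their union, and let $\Delta=C\cap H$ be a general hyperplane section. Since $h_C(2)=h_\Gamma(2)$, (F1) gives
$$h_\Delta(2)\le r+\alpha<2r-1.\tag{8}$$
If $C$ is irreducible, then $\Delta$ is in linearly general position. So (F2) and (8) give $\deg C\le r+\alpha$, as required.

Suppose instead that the $C_p$ are distinct. The monodromy on each $H\cap C_p$ is the full symmetric group. By biduality, distinct curves other than lines have distinct dual hypersurfaces. A small loop around a general point of one of these hypersurfaces transposes two points of one $H\cap C_p$ and fixes the rest of $\Delta$. Hence the monodromy on $\Delta$ is the product of these symmetric groups.

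Let $A\subset\Gamma$ have $r$ elements, and let $p\in A$. The hyperplane $\langle A\rangle$ is transverse to $C_p$ at $p$. Otherwise, by symmetry, the tangent line would lie in every hyperplane spanned by $p$ and $r-1$ other points of $\Gamma$, and these hyperplanes meet only in $p$.

So a hyperplane near $\langle A\rangle$ contains $r$ independent points, one on each $C_p$ with $p\in A$. By monodromy, for general $H$ every such choice of $r$ points is independent. Choosing one point from each $H\cap C_p$ now gives $d\ge2r-1$ points of $\Delta$ in linearly general position. This contradicts (F2) and (8). ∎

## 5. Proof of Theorem B

Let $\Sigma\subset\mathbb P^{p_g-1}$ be the canonical image, of degree $d$. Then
$$h_\Sigma(2)\le h^0(2K)=K^2+p_g-q+1\le5p_g-12.\tag{9}$$
Let $\Gamma\subset\mathbb P^r$ be a general section of codimension two, so $r=p_g-3$. Applying (F1) twice gives $h_\Gamma(2)\le3r-2$.

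Resolve the canonical map on a blow-up $\tilde X$, and let $|M|$ be the moving part of $|K_{\tilde X}|$. Then $\Gamma$ is a divisor of $M|_C$ on a smooth irreducible curve $C\in|M|$, and $h^0(C,\Gamma)\ge r+2$. By Riemann–Roch, $\Gamma$ imposes at most $d-r-1$ conditions on $|K_C|$.

The class $K_C-2M|_C=(K_{\tilde X}-M)|_C$ has an effective representative disjoint from $\Gamma$. Hence
$$h_\Gamma(2)\le d-r-1 .$$
Together with (F2), these bounds give $h_\Gamma(2)=2r+1+\alpha$ with $0\le\alpha\le r-3$, and $d\ge3r+2+\alpha\ge2r+2\alpha+3$.

So Theorem A applies to the generic section $\Gamma$. In particular, the hull of $\Sigma$ meets the generic linear space of codimension two in a set containing a curve through $\Gamma$. The points of $\Gamma$ lie only on components of the hull that contain $\Sigma$. Hence some component $Y\supset\Sigma$ has dimension at least three. It satisfies $h_Y(2)=h_\Sigma(2)$.

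If $\dim Y\ge4$, then (F1) gives
$$h_Y(2)\ge p_g+(p_g-1)+\dots+(p_g-4)=5p_g-10,$$
contrary to (9). So $\dim Y=3$. A general zero-dimensional section $\Delta\subset\mathbb P^{p_g-4}$ of $Y$ satisfies
$$h_\Delta(2)\le K^2-2p_g-q+4\le 2p_g-9<2(p_g-4)+1 .$$
By (F2), $\deg Y\le K^2-2p_g-q+4$. ∎

## 6. Proof of Theorem C

We use the theorem of Miyaoka and Mori [MM]. Let $H$ be a nef divisor on a smooth projective surface $Y$, and let $C$ be an irreducible curve with $K_YC<0$. Then every point of $C$ lies on a rational curve of $H$-degree at most $4\,HC/(-K_YC)$.

**Lemma 7.** *For every $\varepsilon>0$ there is an integer $e$ such that the following holds for all large $N$. Let $Y\subset\mathbb P^N$ be an irreducible surface or threefold of degree at most $(2-\varepsilon)N$. Let $\Sigma\subset Y$ be an irreducible surface spanning $\mathbb P^N$. Then $\Sigma$ contains infinitely many irreducible curves, each spanning a linear space of dimension at most $e$.*

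*Proof.* First let $Y$ be a surface, of degree $\delta$. On a resolution $\tilde Y$, let $H$ be the hyperplane class and $C$ a general hyperplane section. For large $N$ we have $h^0(H|_C)\ge N>\delta/2+1$. By Clifford's theorem $H|_C$ is nonspecial, so $g(C)\le\delta+1-N$. Thus
$$-K_{\tilde Y}C=\delta+2-2g(C)\ge2N-\delta\ge\varepsilon N .$$
By [MM], a general point of $Y$ lies on an irreducible curve of degree at most $8/\varepsilon$. This proves the lemma for surfaces.

Now let $Y$ be a threefold and $y$ a general point of it. Apply the surface case, with $\varepsilon/2$, to general hyperplane sections through $y$. We get infinitely many irreducible curves through $y$ of degree at most $e_0=\lfloor16/\varepsilon\rfloor$.

A hyperplane whose section of $Y$ has multiplicity greater than $e_0$ at $y$ contains all these curves. They therefore lie in a linear space of dimension $e=\binom{e_0+3}{3}$. For $N>e$, this space meets $Y$ in a proper subset containing a surface through $y$.

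So $Y$ is covered by a family of surfaces, each lying in an $e$-plane. Take a one-parameter subfamily sweeping out a dense subset of $Y$, and complete the corresponding curve in the Grassmannian. The resulting one-parameter family of $e$-planes covers all of $Y$, and hence covers $\Sigma$. No member contains $\Sigma$. The members therefore cut out infinitely many curves on $\Sigma$. ∎

**Proposition 8.** *For every $\varepsilon>0$ there is $g_0$ such that, if $K^2\le(4-\varepsilon)p_g$ and $p_g$ is large enough in terms of $\varepsilon$, then $X$ has a fibration with fibres of genus at most $g_0$.*

*Proof.* We claim that $X$ contains infinitely many irreducible curves $A$, each imposing at most $e+1$ conditions on $|K|$, where $e$ depends only on $\varepsilon$. Let $\Sigma$ be the canonical image.

* If $\Sigma$ is a curve, take components of the fibres of the canonical map.
* If $\Sigma$ is a surface and the canonical map has degree at least two, then $\deg\Sigma\le(2-\varepsilon/2)p_g$. Apply Lemma 7 with $Y=\Sigma$.
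* If the canonical map is birational, Theorem B gives a threefold $Y\supset\Sigma$ of degree at most $(2-\varepsilon)p_g+4$. Apply Lemma 7 to it.

In the last two cases we use $\varepsilon/3$ in the lemma and pull the curves back to $X$. This proves the claim.

Put $a=\lfloor(p_g-1)/(e+1)\rfloor$. Any $a$ of these curves lie in one canonical divisor. Since $K$ is nef, all but finitely many of them satisfy $KA\le K^2/a\le5(e+1)$.

Curves of bounded canonical degree form a bounded family. So infinitely many of the $A$ belong to one irreducible algebraic family, and these have $A^2\ge0$. The Hodge index theorem and Noether's inequality $K^2\ge2p_g-4$ give
$$A^2\le (KA)^2/K^2<1$$
for large $p_g$. Hence $A^2=0$, and the curves of this family are the general fibres of a fibration. Their genus is $1+KA/2\le1+5(e+1)/2$. ∎

*Proof of Theorem C.* Fix $g$. If $b_g$ is large, the hypothesis forces $\chi$ to be large. Since $\chi\le p_g+1$, Proposition 8 gives a fibration $X\to B$ with fibre genus $g'\le g_0$, where $g_0$ depends only on $g$.

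The slope inequality [X] states that
$$K^2-8(g'-1)(g(B)-1)\ \ge\ \frac{4(g'-1)}{g'}\bigl(\chi-(g'-1)(g(B)-1)\bigr).$$
It implies $K^2\ge\frac{4(g'-1)}{g'}\chi-4g_0$. Taking $b_g>4g_0$ therefore forces $g'\le g$.

For optimality, note that if $A,A'$ are nef curves of canonical degree at most $\kappa$, the Hodge index theorem gives
$$2AA'\le(A+A')^2\le4\kappa^2/K^2.\tag{10}$$
There are minimal double covers of $\mathbb P^1\times E$, with $E$ elliptic, that are fibred in curves of genus $g+1$ and have $K^2=4gj$ and $\chi=(g+1)j$, for arbitrarily large $j$ [MP2, §2.5(c)]. By (10), for large $j$ they have no fibration of smaller fibre genus. So the coefficient cannot be increased. ∎

## 7. Proof of Theorem D

This deduction follows the approach of Reid and Xiao. Suppose that $\pi_1^{\rm alg}(X)$ is infinite. Choose $g$ with $K^2<\frac{4g}{g+1}\chi$.

In an étale cover, both $K^2$ and $\chi$ are multiplied by the degree. After replacing $X$ by a cover of large degree, we may assume that $K^2>16g^2$ and that Theorem C applies to $X$ and all its connected finite étale covers. Let $f:X\to B$ be a fibration whose general fibre $A$ has genus at most $g$.

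Let $\pi:X'\to X$ be a connected Galois étale cover. Let $A'$ be a general fibre of a fibration of $X'$ with fibre genus at most $g$. The curve $\pi(A')$ moves and has canonical degree at most $2g-2$. By (10) it is a general fibre of $f$, which we may take to be $A$.

Thus $A'$ is a connected component of $\pi^{-1}(A)$. Since $g(A)\ge2$, the étale cover $A'\to A$ has degree at most $g-1$. This degree is the order of the image of $\pi_1(A)$ in the Galois group of $\pi$. As $\pi$ was arbitrary, the image $H$ of $\pi_1^{\rm alg}(A)$ in $\pi_1^{\rm alg}(X)$ is finite.

Give $B$ the orbifold structure defined by the multiple fibres of $f$. There is an exact sequence $\pi_1(A)\to\pi_1(X)\to\pi_1^{\rm orb}(B)\to1$ [Ca, Lemma 4.2]. Profinite completion gives
$$1\to H\to\pi_1^{\rm alg}(X)\to\widehat{\pi_1^{\rm orb}(B)}\to1 .$$

The orbifold group is therefore infinite. So it has a subgroup of finite index isomorphic to $\pi_1(B')$, for a smooth projective curve $B'$ of positive genus. Choose an open subgroup of $\pi_1^{\rm alg}(X)$ that meets $H$ trivially and maps into $\pi_1^{\rm alg}(B')$. It is isomorphic to an open subgroup of $\pi_1^{\rm alg}(B')$, which is the algebraic fundamental group of an étale cover of $B'$. ∎

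## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[AK] T. Ashikaga, K. Konno, Algebraic surfaces of general type with $c_1^2=3p_g-7$, *Tohoku Math. J.* 42 (1990).

[Ca] F. Catanese, Fibred Kähler and quasi-projective groups, *Adv. Geom.* (2003), supplement.

[EGH] D. Eisenbud, M. Green, J. Harris, Higher Castelnuovo theory, *Astérisque* 218 (1993).

[EH] J. Harris, with D. Eisenbud, *Curves in Projective Space*, Presses de l'Université de Montréal, 1982.

[En] M. Enokizono, Slope inequality of fibered surfaces, Morsification conjecture and moduli of curves, arXiv:2307.04311.

[H] Y. O. Hamidoune, An isoperimetric method in additive theory, *J. Algebra* 179 (1996).

[Ko] K. Konno, Algebraic surfaces of general type with $c_1^2=3p_g-6$, *Math. Ann.* 290 (1991).

[LY] Y. Li, P. Yuan, Quadratic hulls of MDS arcs and the Ball–Pepe projection conjecture, arXiv:2612.14978.

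[MM] Y. Miyaoka, S. Mori, A numerical criterion for uniruledness, *Ann. of Math.* 124 (1986).

[MP1] M. Mendes Lopes, R. Pardini, On the algebraic fundamental group of surfaces with $K^2\le3\chi$, arXiv:math/0512483.

[MP2] M. Mendes Lopes, R. Pardini, The geography of irregular surfaces, arXiv:0909.5195.

[Pa] R. Pardini, The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension, *Invent. Math.* 159 (2005).

[Pe] I. Petrakiev, A step in Castelnuovo theory via Gröbner bases, arXiv:math/0604517.

[Pt] G. Petridis, New proofs of Plünnecke-type estimates for product sets in groups, *Combinatorica* 32 (2012).

[R1] M. Reid, $\pi_1$ for surfaces with small $K^2$, in Lecture Notes in Math. 732, Springer, 1979.

[R2] M. Reid, Quadrics through a canonical surface, in Lecture Notes in Math. 1417, Springer, 1990, 191–213.

[S] H. Sun, On the Clifford theorem for surfaces, arXiv preprint, March 2012.

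[X] G. Xiao, Fibered algebraic surfaces with low slope, *Math. Ann.* 276 (1987).
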